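# Cotype two, local convexity and coarse embeddings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove Kalton's conjecture on the three-space problem for local convexity: there is a reflexive Banach space whose dual has cotype 2 and which is not a K-space. The same construction gives a cotype 2 space into which every separable metric space embeds coarsely. We also show that $c_0$ embeds uniformly into no space of cotype 2, so coarse embeddability between Banach spaces does not imply uniform embeddability. In the positive direction, all C\*-algebras, the disc algebra and $H^\infty$ are K-spaces, and the Kalton–Roberts theorem on nearly additive set functions extends to von Neumann algebras.

## 1. Introduction

Scalars are real, and complex spaces are regarded as real spaces. The cotype 2 constant $C_2(Y)$ of a normed space $Y$ is the least $C$ such that
$$\Big(\sum_j\|y_j\|^2\Big)^{1/2}\le C\,\mathbb E\Big\|\sum_j\varepsilon_jy_j\Big\|$$
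for all finite sequences, where the $\varepsilon_j$ are independent random signs.

### The three-space problem

Kalton and Montgomery-Smith [12] used set-functions to obtain convexity in quasi-Banach spaces. They asked how much of Pisier's factorization theory survives for quasi-Banach spaces whose duals have cotype 2, a question taken up in [14]. We address the underlying issue of whether cotype of the dual forces convexity.

A Banach space $X$ is a *K-space* if every quasi-Banach space $Z$ containing a line $L$ with $Z/L\cong X$ is locally convex. A map $f:X\to\mathbb R$ is *quasilinear* if $f(tx)=tf(x)$ for all $t\in\mathbb R$ and
$$|f(x+y)-f(x)-f(y)|\le Q(\|x\|+\|y\|).$$
Let $Q(f)$ be the least such $Q$. Let $K(X)$ be the infimum of the constants $K$ such that every quasilinear $f$ admits a linear, possibly discontinuous, $\ell$ with $|f(x)-\ell(x)|\le KQ(f)\|x\|$. Then $X$ is a K-space if and only if $K(X)<\infty$ [9].

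The main known results are these.

- The space $\ell_1$ is not a K-space (Kalton [9], Ribe [17], Roberts). It follows that the dual of a K-space has finite cotype.
- Spaces of nontrivial type are K-spaces [9].
- Quotients of $\mathcal L_\infty$-spaces are K-spaces (Kalton and Roberts [13]).

Kalton conjectured that $X$ is a K-space whenever $X^*$ has finite cotype (see [10]). This fails even for the best possible cotype.

**Theorem A.** *There is an $\ell_2$-sum $X$ of finite-dimensional spaces such that $C_2(X^*)\le2$ and $X$ is not a K-space.*

### Coarse and uniform embeddings

A map $F$ between metric spaces is a *coarse embedding* if
$$\rho_-(d(x,x'))\le d(Fx,Fx')\le\rho_+(d(x,x'))$$
for finite nondecreasing functions $\rho_\pm$ with $\rho_-(t)\to\infty$. It is a *uniform embedding* if it is injective and $F$ and $F^{-1}$ are uniformly continuous.

Whether the two kinds of embeddability coincide for Banach spaces is a basic open problem of the nonlinear theory surveyed in [11]. It is Problem 1 of [1] and Problem 12 of [19].

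Mendel and Naor [15] showed that cotype obstructs both kinds of embedding when the target has nontrivial type. Cheng and Liu [5] recently constructed, for each $q>2$, a space of cotype $q$ that is both coarsely and uniformly universal for separable metric spaces. At the endpoint $q=2$ the two notions separate.

**Theorem B.**

1. *There is a separable Banach space $Y$ with $C_2(Y)\le2$ into which every separable metric space embeds coarsely.*
2. *The unit ball of $c_0$ does not embed uniformly into any Banach space of cotype 2.*

*In particular, $c_0$ embeds coarsely, but not uniformly, into $Y$.*

The conjecture that cotype $q$ implies metric cotype $q$ with sharp scaling parameter would forbid such a coarse embedding [7, §1.3]. Thus [5] refutes it for $q>2$, and Theorem B refutes it for $q=2$. We do not decide whether uniform embeddability implies coarse embeddability.

### New K-spaces

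Kalton's prediction is correct for several classical spaces. The cases of $K(H)$ and $B(H)$ are recorded as open in [4].

**Theorem C.** *There is an absolute constant $K$ such that $K(X)\le K$ whenever $X$ is a C\*-algebra, the disc algebra, or $H^\infty$.*

**Theorem D.** *There is an absolute constant $K$ with the following property. Let $\mathcal M$ be a von Neumann algebra with no type $I_2$ summand. Let $\mu$ be a bounded real function on its projections such that*
$$|\mu(p+q)-\mu(p)-\mu(q)|\le1\qquad\text{whenever }pq=0.$$
*Then there is a hermitian $\varphi\in\mathcal M^*$ with $|\mu(p)-\varphi(p)|\le K$ for all projections $p$.*

For $\mathcal M=\ell_\infty^n$ this is the Kalton–Roberts theorem [13]; see [8] for recent work on its constant. In general it is a dimension-free stability theorem for Gleason's theorem.

Section 2 contains the construction behind Theorems A and B. Sections 5 and 6 are independent of it.

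## 2. A construction of cotype 2 norms

Let $M$ be a set, and let $c_{00}(M)$ be the space of finitely supported real functions on $M$. Write $\langle g,y\rangle=\sum_xg(x)y(x)$, and let $B_\infty$ be the unit ball of $\ell_\infty(M)$. Sums of sets are Minkowski sums.

A *dictionary* is a nonempty family $\Phi=(\phi_i)_{i\in I}$ of functions $M\to[0,1]$. For a finitely supported probability measure $\sigma$ on $I$, put
$$d_\sigma(x,x')=\Big(\sum_i\sigma_i|\phi_i(x)-\phi_i(x')|^2\Big)^{1/2}.$$
Call $\Phi$ *$(\eta,D)$-thin* if, for every $\sigma$, the set $M$ is covered by at most $D$ closed $d_\sigma$-balls of radius $\eta$.

For $L\ge1$, let $A(\Phi,L)$ consist of the $g\in B_\infty$ that are $L$-Lipschitz for some $d_\sigma$. This set is symmetric and contains $\Phi$. It is convex because $d_\sigma(x,x')$ is concave in $\sigma$.

**Theorem 2.1.** *Let $h\ge4$ be an integer, let $\delta=h^{-1/2}$, and let $D:(0,1)\to\mathbb N$ be any function. There are $\eta_1,\dots,\eta_h\in(0,\delta]$, depending only on $h$ and $D$, with the following property.*

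*Let $\Phi_k$ be an $(\eta_k,D(\eta_k))$-thin dictionary on $M$ for each $k\le h$. Then there is a symmetric convex set $B$ with*
$$\frac1h\sum_k\Phi_k+10\delta B_\infty\ \subset\ B\ \subset\ \frac1h\sum_kA(\Phi_k,\delta/\eta_k)+10\delta B_\infty\tag{1}$$
*such that the norm $\|y\|=\sup_{g\in B}\langle g,y\rangle$ on $c_{00}(M)$ has cotype 2 constant at most 2. If $M$ and the dictionaries are finite, then $B$ is compact.*

As in [5], the norm will be a sum of seminorms, each satisfying a cotype inequality with a later seminorm on the right. In [5] the shift grows with the number of vectors. Here an orthogonality argument gives a shift of one for any number of vectors.

**Proof.** *Parameters.* For each $m\ge0$ there is $\Gamma(m)\ge1$, depending also on $\delta$, with the following property. In the unit ball of a Euclidean space of dimension at most $m$ there are finitely many points $w_l$, and functions $\lambda_l\ge0$ on that ball, such that $\sum_l\lambda_l=1$ and
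$$\Big|v-\sum_l\lambda_l(v)w_l\Big|\le\delta,\qquad\sum_l|\lambda_l(v)-\lambda_l(v')|\le\Gamma(m)|v-v'|.\tag{2}$$
Indeed, take a finite $\delta/2$-net $(w_l)$ and normalize the functions $(\delta-|v-w_l|)_+$.

Set $m_0=0$ and define recursively
$$\Gamma_k=\Gamma(m_{k-1}),\qquad\eta_k=\delta\,\Gamma_k^{-h},\qquad m_k=m_{k-1}+D(\eta_k).$$

*The norm.* For $0\le r\le h$, put
$$p_{k,r}(y)=\sup_{g\in A(\Phi_k,\Gamma_k^r)}\langle g,y\rangle,\qquad N_r=\frac1h\sum_{k=1}^hp_{k,r}.$$
Note that $N_r(y)\le\|y\|_1$. Define
$$B=\frac1{h^2}\sum_{r=0}^{h-1}\sum_{k=1}^hA(\Phi_k,\Gamma_k^r)+10\delta B_\infty.$$
This set satisfies (1), it is compact in the finite case, and
$$\|y\|=\frac1h\sum_{r=0}^{h-1}N_r(y)+10\delta\|y\|_1.$$

*The main estimate.* Fix $y_1,\dots,y_n\in c_{00}(M)$ and write $y_\varepsilon=\sum_j\varepsilon_jy_j$. We claim that, for $0\le r<h$,
$$\Big(\sum_jN_r(y_j)^2\Big)^{1/2}\le\sqrt2\,\mathbb E\big[N_{r+1}(y_\varepsilon)+3\delta\|y_\varepsilon\|_1\big].\tag{3}$$
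The left side is the supremum of
$$S=\frac1h\sum_{k,j}a_j\langle g_{kj},y_j\rangle$$
over unit vectors $a\in\ell_2^n$ and functions $g_{kj}\in A(\Phi_k,\Gamma_k^r)$. Fix such a choice, and let $\sigma_{kj}$ be a measure witnessing the membership of $g_{kj}$.

Define $G_k:M\to\ell_2^n$ by $G_k(x)=(a_jg_{kj}(x))_j$, and put $\sigma_k=\sum_ja_j^2\sigma_{kj}$. Then
$$|G_k(x)|\le1,\qquad|G_k(x)-G_k(x')|\le\Gamma_k^r\,d_{\sigma_k}(x,x').$$
Since $\Gamma_k^r\eta_k\le\delta$, thinness shows that the range of $G_k$ lies within distance $\delta$ of a subspace of dimension at most $D(\eta_k)$.

Let $E_k$ be the sum of the first $k$ of these subspaces, with $E_0=0$. Then $\dim E_k\le m_k$. Let $P_k$ be the orthogonal projection onto $E_k$, and write
$$G_k=P_{k-1}G_k+(P_k-P_{k-1})G_k+(I-P_k)G_k.$$
At each point, the last term has norm at most $\delta$. The middle terms are mutually orthogonal as $k$ varies, so their average has norm at most $h^{-1/2}=\delta$.

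For the first term, apply (2) in $E_{k-1}$, obtaining points $w_{kl}$ and functions $\lambda_{kl}$. Put $u_{kl}=\lambda_{kl}\circ P_{k-1}G_k$. Altogether,
$$\frac1h\sum_kG_k(x)=\frac1h\sum_{k,l}u_{kl}(x)w_{kl}+R(x),\qquad|R(x)|\le3\delta.\tag{4}$$
By (2), every signed sum $\sum_l\pm u_{kl}$ belongs to $A(\Phi_k,\Gamma_k^{r+1})$. Hence
$$\sum_l|\langle u_{kl},y\rangle|\le p_{k,r+1}(y)\qquad(y\in c_{00}(M)).\tag{5}$$

Pair (4) with the vector $(y_j(x))_j$ and sum over $x$. Khintchine's inequality $|v|\le\sqrt2\,\mathbb E|\sum_j\varepsilon_jv_j|$, with the constant of [20], gives
$$\begin{aligned}S&\le\frac1h\sum_{k,l}\big|(\langle u_{kl},y_j\rangle)_j\big|+3\delta\sum_x\big|(y_j(x))_j\big|\\&\le\sqrt2\,\mathbb E\Big[\frac1h\sum_{k,l}|\langle u_{kl},y_\varepsilon\rangle|+3\delta\|y_\varepsilon\|_1\Big].\end{aligned}$$
Together with (5), this proves (3).

*Conclusion.* Use Minkowski's inequality, (3), and $C_2(\ell_1)\le\sqrt2$. Since $h^{-1}N_h\le\delta\|\cdot\|_1$, we obtain
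$$\begin{aligned}\Big(\sum_j\|y_j\|^2\Big)^{1/2}&\le\sqrt2\,\mathbb E\Big[\frac1h\sum_{r=1}^hN_r(y_\varepsilon)+13\delta\|y_\varepsilon\|_1\Big]\\&\le\sqrt2\,\mathbb E\big[\|y_\varepsilon\|+4\delta\|y_\varepsilon\|_1\big]\le1.4\sqrt2\,\mathbb E\|y_\varepsilon\|.\end{aligned}$$
Finally, $1.4\sqrt2<2$. ∎

The bound $C_2\le2$ passes to completions and, by Minkowski's inequality, to $\ell_2$-sums.

## 3. Proof of Theorem A

The classical quasilinear map on $\ell_1$ pairs a vector $a$ with $(\log(\|a\|_1/|a_i|))_i$; see [17]. We use a nonlinear version of this idea. Each function is evaluated at the logarithm of a measure that controls it.

Fix $h\ge10^4$, so that $\delta\le1/100$. Put
$$s(\eta)=2^{1+1/\eta},\qquad D(\eta)=\Big\lceil(2+1/\eta)^{2s(\eta)/\eta^2}\Big\rceil,$$
and take $\eta_1,\dots,\eta_h$ from Theorem 2.1. Choose $N=2^H$ so large that $s(\eta_k)\le\delta N$ for all $k$. Define
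$$M=\Big\{x\in\{0,1,\dots,H\}^N:\sum_i2^{-x_i}\le2\Big\},\qquad\phi_{k,i}(x)=(1-\eta_kx_i)_+,$$
and let $\Phi_k=(\phi_{k,i})_{i\le N}$. The definition of $M$ gives
$$\#\{i:\phi_{k,i}(x)\ne0\}\le s(\eta_k)\qquad(x\in M).\tag{6}$$

**Thinness.** Write $\eta=\eta_k$ and $s=s(\eta)$. Given $\sigma$, call $i$ heavy if $\sigma_i>\eta^2/(2s)$. There are at most $2s/\eta^2$ heavy indices. If $\phi_{k,i}(x)=\phi_{k,i}(x')$ for all heavy $i$, then (6) gives $d_\sigma(x,x')\le\eta$. Each $\phi_{k,i}$ takes at most $2+1/\eta$ values, so $\Phi_k$ is $(\eta,D(\eta))$-thin.

Let $X_h$ be $\mathbb R^M$ with the unit ball $B$ supplied by Theorem 2.1. Then $C_2(X_h^*)\le2$.

**Control measures.** For the dictionary $\Phi_k$ we have $d_\sigma(x,x')\le\eta_k\|x-x'\|_{L_2(\sigma)}$. Apply the right inclusion in (1), and average the $h$ witnessing measures. By concavity, every $g\in X_h$ has a probability vector $\mu_g\in\mathbb R^N$ such that
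$$|g(x)-g(x')|\le\delta\|g\|\big(20+\|x-x'\|_{L_2(\mu_g)}\big)\qquad(x,x'\in M).\tag{7}$$
Choose these vectors so that $\mu_{tg}=\mu_g$ for all $t\ne0$.

For a probability vector $\mu$, define
$$x(\mu)_i=\min\{H,\lceil\log_2(1/\mu_i)\rceil\},$$
with value $H$ if $\mu_i=0$. Since $2^{-x(\mu)_i}\le\mu_i+1/N$, the point $x(\mu)$ lies in $M$.

Suppose that $\nu\ge\mu/3$ is another probability vector. On the support of $\mu$, put $t_i=\nu_i/\mu_i$. Then
$$|x(\mu)_i-x(\nu)_i|\le1+|\log_2t_i|.$$
We have $(\log_2t)^2\le3+2t$ for $t\ge1/3$, and $\sum_i\mu_it_i\le1$. Therefore $\|x(\mu)-x(\nu)\|_{L_2(\mu)}\le1+\sqrt5<4$.

**The quasilinear map.** Define
$$f(g)=g(x(\mu_g)).$$
Then $f(tg)=tf(g)$ for all real $t$, and (7) gives
$$|f(g)-g(x(\nu))|\le24\delta\|g\|\qquad\text{whenever }\nu\ge\mu_g/3.\tag{8}$$
Apply (8) to $g$, $g'$ and $g+g'$, using the single vector $\nu=(\mu_g+\mu_{g'}+\mu_{g+g'})/3$. Evaluation at $x(\nu)$ is linear, so $Q(f)\le48\delta$.

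**Distance from linear maps.** By (1), the functions $g_i=\frac1h\sum_k\phi_{k,i}$ belong to $B$. Let $\nu$ be the average of $\mu_{g_i}$ and the point mass at $i$. Then $x(\nu)_i\le1$, so $g_i(x(\nu))\ge1-\delta$. By (8),
$$f(g_i)\ge1-25\delta.$$
On the other hand, (6) shows that $\bar g=\frac1N\sum_ig_i$ is at most $\delta$ everywhere on $M$. Thus $f(\bar g)\le\delta$, and
$$\frac1N\sum_if(g_i)-f(\bar g)\ge1-26\delta\ge\frac12.$$
The left side is unchanged when a linear map is subtracted from $f$. Hence $\sup_B|f-\ell|\ge1/4$ for every linear $\ell$, and
$$K(X_h)\ge\frac{\sqrt h}{192}.$$

Let $X$ be the $\ell_2$-sum of the spaces $X_h$. Then $C_2(X^*)\le2$. Composing quasilinear maps with the coordinate projections shows that $K(X)\ge\sup_hK(X_h)=\infty$. ∎

## 4. Proof of Theorem B

**Lemma 4.1.** *There is a function $D:(0,1)\to\mathbb N$ such that, on every metric space $(M,d)$ and for every $\eta\in(0,1)$, the dictionary*
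$$\phi_v^\eta(x)=\Big(1-\frac\eta4\log\max\{1,d(v,x)\}\Big)_+\qquad(v\in M)$$
*is $(\eta,D(\eta))$-thin.*

**Proof.** Let $J$ be the least integer with $2^J\ge e^{4/\eta}$, and put $\tau=\eta^2/4$. Fix $\sigma$, and write $B(x,r)$ for closed balls in the metric $d$.

For $0\le j\le J$, let $M_j$ consist of those $x$ for which $j$ is the least nonnegative integer with $\sigma(B(x,2^j))\ge\tau$. If $x$ and $x'$ belong to none of these sets, then $d_\sigma(x,x')^2\le2\tau\le\eta^2$.

In $M_j$, choose a maximal set of points whose balls of radius $2^j$ are disjoint. It has at most $1/\tau$ elements. Every $x\in M_j$ is within distance $2^{j+1}$ of a chosen point $x'$.

Discard the $v$ in $B(x,2^{j-1})\cup B(x',2^{j-1})$ if $j\ge1$, and discard nothing if $j=0$. The discarded mass is at most $2\tau$. For every remaining $v$, the numbers $\max\{1,d(v,x)\}$ and $\max\{1,d(v,x')\}$ are at least $2^{j-1}$ and differ by at most $2^{j+1}$. They are therefore within a factor of 5, and
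$$d_\sigma(x,x')^2\le2\tau+\Big(\frac{\eta\log5}4\Big)^2\le\eta^2.$$
So $D(\eta)=1+\lceil(J+1)/\tau\rceil$ works. ∎

**Proof of part 1.** Every separable metric space embeds isometrically in $C[0,1]$. It therefore suffices to embed coarsely a countable 1-dense subset $M$ of $C[0,1]$.

For $n\ge1$, apply Theorem 2.1 with $h=16^n$ and $\Phi_k=(\phi_v^{\eta_k})_{v\in M}$. Let $Y_n$ be the completion of $c_{00}(M)$ in the resulting norm, and let $e_x$ be the indicator of $\{x\}$.

Each $\phi_v^\eta$ is $\eta$-Lipschitz. Hence (1) gives
$$\|e_x-e_{x'}\|_{Y_n}\le4^{-n}(20+d(x,x')).$$
Put $b_n=\max_ke^{4/\eta_k}$. Testing against $\frac1h\sum_k\phi_x^{\eta_k}\in B$ gives
$$\|e_x-e_{x'}\|_{Y_n}\ge1\qquad\text{if }d(x,x')\ge b_n.$$

Let $Y$ be the $\ell_2$-sum of the $Y_n$. It is separable and $C_2(Y)\le2$. Fix $o\in M$ and define $F(x)=(2^n(e_x-e_o))_{n\ge1}$. Then
$$\|F(x)-F(x')\|\le20+d(x,x'),$$
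while $\|F(x)-F(x')\|\ge2^n$ if $d(x,x')\ge b_n$. Thus $F$ is a coarse embedding. ∎

**Proof of part 2.** We use smoothing, in the tradition of [2, 7]. Let $Y$ have cotype 2, and let $F:B_{c_0}\to Y$ be uniformly continuous with modulus $\omega$.

Fix $0<s<1/4$ and a smooth real function $q$ supported in $[-s,s]$ with $\int q^2=1$. For $n>16$, restrict $F$ to $[-1,1]^n$ and put
$$P(z)=\prod_{j=1}^nq(z_j)^2,\qquad\widetilde F(x)=\int F(x+z)P(z)\,dz.$$
The map $\widetilde F$ is smooth near $[0,\frac12]^n$, and $\|\widetilde F-F\|\le\omega(s)$ there.

Fix $u\in\{-1,1\}^n$. The partial derivatives of $\prod_jq(z_j)$ are orthogonal in $L_2$. By Cauchy–Schwarz,
$$\|\partial_uP\|_1\le2\sqrt n\,\|q'\|_2.$$
Let $t=n^{-1/2}$ and $F_t(x)=t^{-1}\int_0^tF(x+\tau u)\,d\tau$. Then $\|F-F_t\|\le\omega(t)$ and $\|\partial_uF_t\|\le\omega(t)/t$. Moreover,
$$\partial_u\widetilde F(x)=\int\partial_uF_t(x+z)P(z)\,dz-\int(F-F_t)(x+z)\,\partial_uP(z)\,dz.$$
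Consequently
$$\Big\|\sum_ju_j\partial_j\widetilde F(x)\Big\|\le\sqrt n\,(1+2\|q'\|_2)\,\omega(n^{-1/2}).$$
This holds for every $u$, so cotype 2 gives
$$\frac1n\sum_j\|\partial_j\widetilde F(x)\|\le C_2(Y)(1+2\|q'\|_2)\,\omega(n^{-1/2})=:\theta_n.$$

Average over $x\in[0,\frac12]^n$. For some $j$, there is a segment crossing this cube in the $j$th coordinate direction on which the average of $\|\partial_j\widetilde F\|$ is at most $\theta_n$. Its endpoints satisfy
$$\|x-x'\|_\infty=\tfrac12,\qquad\|F(x)-F(x')\|\le2\omega(s)+\theta_n.$$
Let $n\to\infty$ and then $s\to0$. The last bound tends to zero, so $F$ is not a uniform embedding. ∎

## 5. C\*-algebras and nearly additive measures

If $Q(f)\le1$, induction gives
$$\Big|f\Big(\sum_{i=1}^dy_i\Big)-\sum_{i=1}^df(y_i)\Big|\le d\sum_{i=1}^d\|y_i\|.\tag{9}$$
We also need a standard consequence of the Hahn–Banach theorem.

**Lemma 5.1.** *Let $f$ be quasilinear on $X$. Suppose that $\sum_{i=1}^Nf(x_i)\le KN$ for all $N$ and all $x_1,\dots,x_N\in B_X$ with sum zero. Then $|f-\ell|\le K\|\cdot\|$ for some linear $\ell$.*

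**Proof.** Let $z_i$ be finitely many nonzero vectors with sum zero. Replace each $z_i$ by $n_i=\lceil T\|z_i\|\rceil$ copies of $Tz_i/n_i$, and let $T\to\infty$. This gives $\sum f(z_i)\le K\sum\|z_i\|$. Therefore
$$p(x)=\inf\Big\{\sum_i\big(K\|z_i\|-f(z_i)\big):\sum_iz_i=x\Big\}$$
is at least $-K\|x\|-f(x)$. It is thus a finite sublinear functional. Choose a linear $\ell$ with $-\ell\le p$. Then $f-\ell\le K\|\cdot\|$, and oddness gives the other inequality. ∎

Kalton and Roberts used concentrators to recombine sets. The next criterion replaces that recombination by vector-valued flows, and needs no lattice structure.

**Proposition 5.2.** *Suppose there are arbitrarily large connected graphs $(V,E)$, of degree at most $d$, such that every $\varphi:V\to X^*$ satisfies*
$$\frac1{|V|^2}\sum_{u,v}\|\varphi_u-\varphi_v\|\le\gamma\max_{uv\in E}\|\varphi_u-\varphi_v\|.\tag{10}$$
*Then $K(X)\le2d\gamma$.*

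**Proof.** Let $Q(f)\le1$, and let $(x_v)_{v\in V}\subset B_X$ have sum zero. A *flow* is a family $y_{uv}=-y_{vu}\in X$ indexed by the edges. Its *divergence* at $v$ is $\sum_{u\sim v}y_{vu}$.

By connectedness, divergence maps the flows onto the zero-sum families. By Hahn–Banach, the infimum of $\sum_E\|y_{uv}\|$ over flows with divergence $(x_v)$ equals
$$\sup\Big\{\sum_v\varphi_v(x_v):\max_{uv\in E}\|\varphi_u-\varphi_v\|\le1\Big\}.$$
Since $\sum_v\varphi_v(x_v)=|V|^{-1}\sum_{u,v}(\varphi_v-\varphi_u)(x_v)$, this supremum is at most $\gamma|V|$.

Choose such a flow with total norm at most $\gamma|V|+1$, and apply (9) at each vertex. The terms $f(y_{uv})$ cancel in pairs, leaving
$$\sum_vf(x_v)\le2d(\gamma|V|+1).$$

Given a zero-sum family of $N$ vectors in $B_X$, place $\lfloor|V|/N\rfloor$ copies of it on $V$ and put zeros on the remaining vertices. Let $|V|\to\infty$ and apply Lemma 5.1. ∎

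**Proof of Theorem C for C\*-algebras.** We verify (10) by the Mazur map method used by Ozawa [16]. The dual of a C\*-algebra $X$ is the noncommutative space $L_1(X^{**})$.

By Ricard's theorem [18] and homogeneity, the Mazur map $m(u|\varphi|)=u|\varphi|^{1/2}$ into the Hilbert space $L_2(X^{**})$ satisfies $\|m\varphi\|_2^2=\|\varphi\|_1$ and
$$\begin{aligned}\|m\varphi-m\psi\|_2^2&\le C\|\varphi-\psi\|_1,\\\|\varphi-\psi\|_1&\le C\|m\varphi-m\psi\|_2\big(\|m\varphi\|_2+\|m\psi\|_2\big),\end{aligned}$$
with $C$ absolute.

Take a family of 3-regular expanders. Their spectral gap gives an absolute $\gamma_0$ such that all Hilbert-valued maps $\xi$ satisfy
$$\operatorname{Ave}_{u,v}\|\xi_u-\xi_v\|^2\le\gamma_0\max_{uv\in E}\|\xi_u-\xi_v\|^2.$$

Let $\Delta$ be the left side of (10), and let $L$ be the maximum on its right side. After subtracting the mean of $\varphi$, we have $\operatorname{Ave}_v\|\varphi_v\|\le\Delta$. Cauchy–Schwarz now gives
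$$\Delta\le C(\gamma_0CL)^{1/2}(4\Delta)^{1/2}.$$
So (10) holds with $\gamma=4C^3\gamma_0$. ∎

**Proof of Theorem D.** We use the Mackey–Gleason theorem [3]: a bounded, finitely additive function on the projections of a von Neumann algebra with no type $I_2$ summand extends to a bounded linear functional.

Suppose Theorem D fails. After subtracting hermitian functionals and rescaling, we obtain algebras $\mathcal M_n$ and functions $\mu_n$ such that:

- $|\mu_n|\le2$;
- the additivity defect of $\mu_n$ tends to zero;
- $\mu_n$ has uniform distance 1 from the restrictions of bounded hermitian functionals.

Fix a free ultrafilter $\mathcal U$. The function $(p_n)\mapsto\lim_{\mathcal U}\mu_n(p_n)$ is bounded and finitely additive on the projections of the $\ell_\infty$-sum of the $\mathcal M_n$. This sum has no type $I_2$ summand, so the function extends to a bounded linear functional $\varphi$.

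Since $\mu_n(0)\to0$, the functional $\varphi$ vanishes on projections supported outside a member of $\mathcal U$. By the spectral theorem and continuity, it vanishes on every $(x_n)$ with $\lim_{\mathcal U}\|x_n\|=0$.

For self-adjoint $x\in\mathcal M_n$ of norm one, binary expansion of $x_+$ and $x_-$ by a fixed Borel rule gives
$$x=\sum_{k\ge1}2^{-k}(p_k-q_k)$$
with projections $p_k,q_k$. Put
$$f_n(x)=\sum_{k\ge1}2^{-k}\big(\mu_n(p_k)-\mu_n(q_k)\big).$$
This function is odd. Extend it homogeneously to the self-adjoint part, so that $|f_n(x)|\le4\|x\|$.

For every bounded self-adjoint sequence $(x_n)$,
$$\lim_{\mathcal U}f_n(x_n)=\varphi((x_n)).\tag{11}$$
For norm-one elements this follows from uniform convergence of the series. In general, write $x_n=t_nu_n$ with $\|u_n\|=1$. Replacing $t_n$ by $\lim_{\mathcal U}t_n$ changes neither side.

Apply (11) to sequences that nearly attain the relevant suprema. Linearity of $\varphi$ and its definition give
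$$\lim_{\mathcal U}Q(f_n)=0,\qquad\lim_{\mathcal U}\sup_p|f_n(p)-\mu_n(p)|=0.$$
Now apply Theorem C to $x\mapsto f_n((x+x^*)/2)$. We obtain real-linear maps $\ell_n$ whose distance from $f_n$ on the self-adjoint unit ball tends to zero along $\mathcal U$. They are bounded because the $f_n$ are bounded, so they define hermitian functionals. This contradicts the third property of $\mu_n$. ∎

## 6. The disc algebra and $H^\infty$

Here we run the Kalton–Roberts recombination along a Brownian path, using holomorphic martingales as in Varopoulos [21]. The matching must be chosen without knowledge of the future. This is made possible by the following lemma of Feldman, Friedman and Pippenger [6], whose proof we include.

**Lemma 6.1.** *Let $a\ge1$ be an integer. Suppose that, in a finite bipartite graph, every set $S$ of at most $2a$ inputs has at least $2|S|$ neighbouring outputs. Inputs are switched on and off one at a time, with at most $a$ on at once.*

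*Then there is a rule, depending only on the past, that assigns a free adjacent output to each input when it is switched on. The input occupies that output until it is switched off.*

**Proof.** Let $b(S)$ be the number of free neighbours of $S$ minus the number of its members that are off. This function is submodular. We maintain $b(S)\ge0$ for $|S|\le2a$. This holds initially, and switching off never decreases $b$.

Call $S$ critical if $|S|\le2a$ and $b(S)=0$. Then $2|S|-a\le|S|$, so $|S|\le a$. Submodularity now shows that unions of critical sets are critical.

To switch on $i$, let $S_0$ be the largest critical set not containing $i$. Since $b(S_0\cup\{i\})\ge0$, the input $i$ has a free neighbour that is not adjacent to $S_0$. Assigning this neighbour preserves the condition. ∎

Let $N=10^4a$. There is a graph as in the lemma with $N$ inputs of degree at most 4 and $N/4$ outputs of degree at most 16. Indeed, take the union of four independent uniformly random 4-to-1 maps. The probability that expansion fails is at most
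$$\sum_{s=1}^{2a}\binom Ns\binom{N/4}{2s}\Big(\frac{8s}N\Big)^{4s}\le\sum_{s=1}^{2a}\Big(\frac{64e^3s}N\Big)^s<1.$$
Fix such a graph, and put $\beta=48^{-2}$.

**Lemma 6.2.** *Let $X$ be the disc algebra or $H^\infty$, and let $x_1,\dots,x_N\in B_X$. Suppose that at each point $z$ of the open disc at most $a$ indices satisfy $|x_i(z)|\ge\beta/16$. Then there are $y_{ij}\in X$, indexed by the edges, with*
$$\sum_{j\sim i}y_{ij}=x_i,\qquad\sum_{i\sim j}|y_{ij}(z)|\le3\quad(|z|<1).$$

**Proof.** First suppose that the $x_i$ are holomorphic near the closed disc and satisfy the hypothesis on it. Let $W_t$ be complex Brownian motion from 0, stopped at its exit time $T$ from the disc.

Switch $i$ on when $|x_i(W_t)|\ge\beta$, and switch it off when this quantity next falls to $\beta/16$. Process simultaneous switches in a fixed order. By uniform continuity, there are almost surely finitely many switches. At most $a$ indices are on at once, so Lemma 6.1 applies.

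Let $c(i)$ be the output most recently assigned to $i$. Before the first assignment, let it be any fixed neighbour. Call the edges $ij$ with $j\ne c(i)$ *old*. Define continuous adapted processes $Y_{ij}$ by these rules.

- At time zero, after the initial assignments, the old entries are zero.
- While $i$ is off, its old entries are constant.
- If $i$ is switched on at time $\tau$, then while it remains on its old entries are
$$Y_{ij}(t)=Y_{ij}(\tau)\big(x_i(W_t)/x_i(W_\tau)\big)^{1/2},$$
where the square root is continued along the path from the value 1.
- The entry $Y_{i,c(i)}$ is determined by $\sum_jY_{ij}(t)=x_i(W_t)$. A new assignment changes $c(i)$ but changes no value.

Let $s_i$ be the sum of the moduli of the old entries of $i$. We claim that $s_i\le2\beta$ just after each switch-on. This is clear the first time. If it holds at one switch-on, then $s_i\le2\sqrt\beta$ while $i$ stays on, and $s_i\le\beta/2$ throughout the following off period. At the next switch-on, $|x_i|=\beta$, so
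$$\sum_j|Y_{ij}|\le\beta+2(\beta/2)=2\beta.$$
This proves the claim.

It follows that $|Y_{ij}|\le3\sqrt\beta$ unless $i$ is on and $j=c(i)$. In that case $|Y_{ij}|\le1+2\sqrt\beta$. Each output has at most one such exceptional input, so
$$\sum_{i\sim j}|Y_{ij}|\le1+48\sqrt\beta=2.$$

Between switches, $Y_{ij}$ is locally a holomorphic function of $W_t$. By Itô's formula, $Y_{ij}(t)W_t^n$ is a local martingale, and it is bounded. Hence
$$\mathbb E[Y_{ij}(T)W_T^n]=0\qquad(n\ge1).$$
As $W_T$ is uniform on the circle, the function
$$y_{ij}(\zeta)=\mathbb E[Y_{ij}(T)\mid W_T=\zeta]$$
belongs to $H^\infty$. These functions satisfy the conclusion with 2 in place of 3.

For general $x_i\in H^\infty$, apply this to $x_i(rz)$ and take a normal limit as $r\uparrow1$. If the $x_i$ lie in the disc algebra, replace the resulting $y_{ij}(z)$ by $y_{ij}(rz)$, and add $x_i(z)-x_i(rz)$ to one entry for each $i$. For $r$ close to 1 the bound 3 holds. ∎

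**Completion of the proof of Theorem C.** Let $X$ be the disc algebra or $H^\infty$, and let $Q(f)\le1$. For $N=10^4a$, put
$$\kappa_N=\sup\Big\{\frac1N\sum_{i=1}^Nf(x_i):x_i\in B_X,\ \sum_ix_i=0\Big\}.$$
This is finite by (9).

Choose a doubly stochastic $N\times N$ matrix $(t_{il})$ whose norm on the zero-sum vectors of $\ell_2^N$ is at most $\beta/1600$. We may take it to have at most $k$ nonzero entries per row, with $k$ absolute: use a fixed power of the lazy random walk on a bounded-degree expander.

Given a family $(x_i)$ as in the definition of $\kappa_N$, set $\tilde x_i=\sum_lt_{il}x_l$. These functions lie in $B_X$, have sum zero, and satisfy
$$\sum_i|\tilde x_i(z)|^2\le(\beta/1600)^2N=(\beta/16)^2a.$$
So Lemma 6.2 applies to them. Put $z_j=\sum_{i\sim j}y_{ij}$. Then $\|z_j\|\le3$ and $\sum_jz_j=0$.

Apply (9) to the averages defining $\tilde x_i$, then at the inputs, and then at the outputs. This gives
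$$\sum_if(x_i)\le CN+\sum_{j=1}^{N/4}f(z_j)$$
with $C$ absolute. Four copies of each $z_j/3$ form a zero-sum family of $N$ elements of $B_X$. Therefore $\sum_jf(z_j)\le\frac34N\kappa_N$.

We conclude that $\kappa_N\le C+\frac34\kappa_N$, so $\kappa_N\le4C$. Repeating a family $10^4$ times gives the same bound for every $N$. Lemma 5.1 yields $K(X)\le4C$. ∎
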